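# Long edges force Koszul toric rings and linear syzygies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a lattice $d$-polytope. We prove that the toric ring of $P$ is Koszul, and hence defined by quadrics, if every edge has lattice length at least $2d$. It satisfies Green's property $N_p$ if every edge has length at least $\min\{(p+1)d,\ p+2d^2-d\}$. Both results hold over every field, with no smoothness, simplicity or divisibility assumption. The case $p=0$ lowers the known edge-length bound for the integer decomposition property from $2d(d+1)$ to $d$, which is within one of optimal. The proofs apply the convex-normal pairs of Haase and Hofmann to homology classes.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a lattice polytope of dimension $d\ge1$, and let $\operatorname{len}(P)$ be the least lattice length of an edge. For a field $\Bbbk$ put
$$R=\bigoplus_{n\ge0}\Bbbk\,(nP\cap\mathbb Z^d),\qquad S=\operatorname{Sym}(R_1).$$
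Thus $R$ is the section ring of an ample line bundle $L$ on a projective toric variety, and $\operatorname{len}(P)$ is the least degree of $L$ on an invariant curve.

The ring $R$ is *Koszul* if $\operatorname{Tor}^R_i(\Bbbk,\Bbbk)_j=0$ for $i\ne j$. It has *property $N_p$* if $\operatorname{Tor}^S_i(R,\Bbbk)_j=0$ for $i\le p$ and $j\ge i+2$. Property $N_0$ is the integer decomposition property (IDP). Property $N_1$ adds that the toric ideal is generated by quadrics. Deciding IDP, quadratic generation and Koszulness are the first three questions in [AIM].

**The problem.** Gubeladze showed that long edges force IDP. Do they also force quadratic equations, Koszulness and $N_p$, with a bound that is independent of the toric variety?

### Previous results

*Dilations.* For a lattice $d$-polytope $Q$ and a positive integer $c$, the ring of $cQ$ is Koszul if $c\ge d$ (Bruns, Gubeladze and Trung [BGT]). It satisfies $N_p$ if $c\ge d-1+p$ (Hering, Schenck and Smith [HSS]).

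These theorems, and the multigraded versions in [HSS], require $L$ to be a product of many globally generated bundles. Long edges give no such factorization. For example, the Chinese remainder theorem produces lattice simplices with arbitrarily long edges whose lengths have no common divisor.

*Edges of independent lengths.* Gubeladze [G] proved IDP when $\operatorname{len}(P)\ge4d(d+1)$, and for simplices when $\operatorname{len}(P)\ge d(d+1)$. Haase and Hofmann [HH] lowered the general bound to $2d(d+1)$. González and Zhu [GZ] proved very ampleness when $\operatorname{len}(P)\ge d-1$. Song and Zhu conjecture that $d-1$ also suffices for IDP. See [SWZ], which asks for a bound linear in $d$ and treats simplices of dimension 3 and most simplices of dimension 4.

To my knowledge, no edge-length bound valid for all lattice $d$-polytopes was known for quadratic generation, for Koszulness, or for any $N_p$ with $p\ge1$, beyond the case of polygons.

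### New results

**Theorem 1.** *Let $P$ be a lattice $d$-polytope, $\Bbbk$ a field, and $p\ge0$.*

*(a) If $\operatorname{len}(P)\ge2d$, then $R$ is Koszul.*

*(b) If $\operatorname{len}(P)\ge\min\{(p+1)d,\ p+2d^2-d\}$, then $R$ satisfies $N_p$.*

*In particular, $P$ has the IDP if $\operatorname{len}(P)\ge d$.*

For a polytope $Q$, let $G(Q)$ be the union of the sets $(v+\mathbb Z^d)\cap Q$ over the vertices $v$ of $Q$. Following [HH], the pair $(Q,Q')$ is *convex-normal* if $Q+Q'=G(Q)+Q'$. Lattice length makes sense for any real segment with rational direction.

**Theorem 2.** *Let $Q,Q'\subset\mathbb R^d$ be $d$-polytopes with the same rational normal fan. If all their edges have lattice length at least $d$, then $(Q,Q')$ is convex-normal. The constant $d$ is optimal.*

The criterion in [HH] requires each edge of $Q'$ to be at least $d$ times as long as the corresponding edge of $Q$. We will need pairs in which $Q$ is far larger than $Q'$. For the pair $((c-1)P,P)$ with $c\ge 2$, the bound in [G] is $cd(d+1)$, and [G, §5] leaves open whether a bound independent of $c$ exists. Theorem 2 provides one.

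### Sharpness

For $d\ge3$ let $\Delta=\operatorname{conv}(0,e_1,\dots,e_{d-1},e_1+\dots+e_{d-1}+de_d)$. The least real dilate of $\Delta$ that contains a lattice point with last coordinate $1$ has factor $d-2+2/d$. So $2(d-2)\Delta$ contains such a point and $(d-2)\Delta$ does not. Hence $(d-2)\Delta$ fails IDP. This standard example shows that every threshold in Theorem 1 must be at least $d-1$.

Also, $\mathcal O_{\mathbb P^d}(c)$ fails $N_{3c-2}$ for $d\ge2$ and $c\ge3$ [OP].

Thus (a) has the right order in $d$. Part (b) has the right order in $d$ for fixed $p$, and in $p$ for fixed $d\ge2$. I do not determine the exact thresholds. In particular, the Song–Zhu conjecture remains open when $\operatorname{len}(P)$ equals $d-1$.

### Method

The idea taken from [G] and [HH] is to cover a Minkowski sum by lattice translates of a *real* summand. This allows us to work with $A=P/\ell$, which need not be a lattice polytope. We first show that syzygies are generated in small real degrees. Convex-normality then moves those degrees to lattice points.

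## 2. Convex-normal pairs

**Lemma 3.** *Let $(u_e)_{e\in E}$ be a finite family of nonzero vectors in $\mathbb Z^d$, with real span $W$. Let $t\in\mathbb R^E$ be a convex combination of the indicator vectors $\mathbf 1_I$ of subfamilies $I$ that are bases of $W$. Then*
$$\sum_e t_e[0,u_e]+(W\cap\mathbb Z^d)=W.$$

*Proof.* By a limit argument we may assume that every basis has positive coefficient in the combination. We use the scaling of Barthe [B] and Forster [F]. Choose coordinates on $W$, and for $\xi\in\mathbb R^E$ put $H(\xi)=\sum_e \exp(\xi_e)\,u_eu_e^{\mathsf T}$. By the Cauchy–Binet formula,
$$\log\det H(\xi)-t\cdot\xi=\log\sum_I\det(u_e:e\in I)^2\exp\big((\mathbf 1_I-t)\cdot\xi\big).$$
This function depends only on the projection of $\xi$ to the span of the vectors $\mathbf 1_I-t$. It tends to infinity on that span, because $0$ is a strictly positive combination of those vectors. So it attains a minimum. There we have $t_e=\exp(\xi_e)\,u_e^{\mathsf T}H^{-1}u_e$.

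Put $\langle x,x'\rangle=x^{\mathsf T}H^{-1}x'$. The identity $x=HH^{-1}x$ becomes
$$x=\sum_e t_e\frac{\langle x,u_e\rangle}{\langle u_e,u_e\rangle}\,u_e\qquad(x\in W).$$
If $x$ is a shortest vector in its class modulo $W\cap\mathbb Z^d$, then $|\langle x,u_e\rangle|\le\frac12\langle u_e,u_e\rangle$ for all $e$. Hence every class meets $\sum_e t_e[-u_e/2,u_e/2]$, which is a translate of our zonotope. ∎

For the rest of this section, $A$ and $B$ are $d$-polytopes with the same rational normal fan and with all edges of lattice length at least $1$. Write $a_v,b_v$ for corresponding vertices.

A *dart* is a pair $e=(v,u)$, where $u$ is the primitive vector along an edge leaving $a_v$. Put
$$a_e=a_v,\qquad b_e=b_v,\qquad u_e=u,\qquad m_e=a_v+b_v+u.$$
Then $a_e+[0,u_e]\subset A$ and $b_e+[0,u_e]\subset B$.

Let $\mathcal I$ be the convex hull of the indicator vectors of the sets of darts whose vectors $u_e$ are linearly independent. For $t\in\mathcal I$ write $|t|=\sum t_e\le d$. For $y\in d(A+B)$ define
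$$r(y)=\max\Big\{|t| : t\in\mathcal I,\ \ y\in\sum_e t_em_e+(d-|t|)(A+B)\Big\}.$$
This is the value of a feasible linear program. So $r$ is a concave polyhedral function, which we extend by $-\infty$ outside $d(A+B)$. At each $y\in d(A+B)$ it has a *supergradient*: a linear form $w$ with $r(y')\le r(y)+w(y'-y)$ for all $y'$.

**Proposition 4.** *Let $w$ be a supergradient of $r$ at $y\in d(A+B)$, and let $F$ be the face of $A$ on which $w$ is minimal. For every $q_0\in\operatorname{aff}(dF)$ there is a point $q\in q_0+\mathbb Z^d$ with $q\in dA$ and $y-q\in dB$.*

*Proof.* Translate $A$ and $B$ so that $a_v=b_v=0$ for one vertex $a_v$ of $F$. Then $w$ has minimum $0$ on both polytopes. Write
$$y=\sum t_em_e+(d-|t|)(a+b),\qquad t\in\mathcal I,\quad |t|=r(y),\quad a\in A,\quad b\in B.$$
By the supergradient inequality, $(t,a,b)$ maximizes
$$\sum t_e\big(1-w(m_e)\big)-(d-|t|)\,w(a+b)$$
over $\mathcal I\times A\times B$. So we may assume $a\in F$, and $t$ maximizes the first sum over $\mathcal I$.

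Let $E_+=\{e:w(m_e)<1\}$, and let $W$ be the span of the $u_e$ with $e\in E_+$. An independent set of maximum weight contains no dart of negative weight. By the exchange property, it meets $E_+$ in a basis of $W$. Therefore $t_e=0$ whenever $w(m_e)>1$, and $(t_e)_{e\in E_+}$ satisfies the hypothesis of Lemma 3.

*Claim 1: if $w(a_v+b_v)\le1$, then $a_v\in W$.* All darts of $F$ lie in $E_+$, so $F\subset W$. If $a_v\notin F$, there is a dart $(v,u)$ with $w(u)<0$. It lies in $E_+$, so $u\in W$. The other end of this edge also satisfies the hypothesis, with a smaller value of $w$. The claim follows by induction.

*Claim 2: if $w(m_e)\le1$, then $a_e$ or $a_e+u_e$ lies in $W$.* If $w(u_e)\ge0$, Claim 1 gives $a_e\in W$. Suppose $w(u_e)<0$. The other ends of the two edges are $a_e+\alpha u_e$ and $b_e+\beta u_e$, with $\alpha,\beta\ge1$. Claim 1 gives $a_e+\alpha u_e\in W$, so we are done if $\alpha=1$. If $\alpha>1$, the reverse dart $e'$ satisfies
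$$w(m_{e'})=w(m_e)+(\alpha+\beta-2)\,w(u_e)<1.$$
Then $u_e\in W$, and hence $a_e\in W$.

Now consider the points
$$q=\sum_e t_e(a_e+\theta_eu_e)+(d-|t|)a,\qquad\theta_e\in[0,1].$$
Each lies in $dA$ and satisfies
$$y-q=\sum_e t_e\big(b_e+(1-\theta_e)u_e\big)+(d-|t|)b\in dB.$$
For $e\notin E_+$ with $t_e>0$, use Claim 2 to fix $\theta_e$ so that $a_e+\theta_eu_e\in W$. For $e\in E_+$, the whole segment $a_e+[0,u_e]$ lies in $W$. As these remaining $\theta_e$ vary, $q$ sweeps out a translate of $\sum_{e\in E_+}t_e[0,u_e]$ inside $W$. Since $q_0\in W$, Lemma 3 finishes the proof. ∎

**Proof of Theorem 2.** Let $y\in Q+Q'$. Apply Proposition 4 with $A=Q/d$ and $B=Q'/d$, taking $q_0$ to be a vertex of $dF$. This gives $y\in G(Q)+Q'$.

For optimality, let $\Delta$ be a unimodular $d$-simplex, and take $Q=d\Delta$ and $Q'=s\Delta$ with $0<s<d$. Put $\theta=(s+1)/(d+1)<1$. The point of $Q+Q'$ with homogeneous coordinates $(d-1+\theta,\theta,\dots,\theta)$ dominates no nonnegative integer vector of sum $d$. So it is not in $G(Q)+Q'$. ∎

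## 3. Generating cycles in real degrees

From now on $0<\ell\le\operatorname{len}(P)$. The value of $\ell$ will be chosen in each proof. Work in $\mathbb R^{d+1}$, write $\operatorname{ht}$ for the last coordinate, and put
$$A=(P/\ell)\times\{1\},\qquad C=\mathbb R_{\ge0}A,\qquad\Gamma=\mathbb Z^d\times\ell\mathbb Z.$$
The edges of $A$ have length at least $1$, and $R=\Bbbk[C\cap\Gamma]$, graded by $\deg=\operatorname{ht}/\ell$. Write $x\le z$ if $z-x\in C$. Let $G=\ell A\cap\Gamma$, the set of lattice points of $P$.

A *labelled complex of length $m$* is a finite-dimensional chain complex $K$ over $\Bbbk$ in degrees $0,\dots,m$, together with a homogeneous basis. Each basis element $\sigma$ has a label $z_\sigma\in C$, and $\partial\sigma$ involves only basis elements with labels $\le z_\sigma$.

Let $K(x)$ be the subcomplex spanned by the $\sigma$ with $z_\sigma\le x$. Put $T(x)=H_m(K(x))$. This is a subspace of $K_m$, and it increases with $x$. Since $C$ is closed,
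$$K(x')\subset K(x)\quad\text{for all $x'$ sufficiently near $x$.}\tag{1}$$
For a polytope $O\subset\mathbb R^{d+1}$ put $K(O)=\sum_{x\in O}K(x)$.

**Lemma 5.** *Let $c$ be an $m$-cycle of $K(O)$.*

*(a) If $H_i(K(x))=0$ for all $i<m$ and $x\in O$, then $c\in\sum_{x\in O}T(x)$.*

*(b) Suppose that $H_i(K(x))=0$ for all $i<m-1$ and $x\in O$. Let $\varphi$ be a linear map on $K_m$. Suppose that for each $x\in O$ there is a linear map $\psi_x$ on the $(m-1)$-cycles of $K(x)$ with $\varphi=\psi_x\partial$ on $K(x)_m$. Suppose also that $\psi_{x'}$ is a restriction of $\psi_x$ for all $x'\in O$ sufficiently near $x$. Then $\varphi(c)=0$.*

*Proof.* Triangulate $O$ so that each polytope $O_\sigma=O\cap(z_\sigma+C)$ is a subcomplex. In the tensor product of the simplicial chain complex of $O$ with $K$, let $M$ be spanned by the $\tau\otimes\sigma$ with $\tau\subset O_\sigma$. This is a subcomplex.

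The augmentation gives a chain map $\varepsilon:M\to K(O)$. Filter both sides by the degree of $\sigma$. Each nonempty $O_\sigma$ is contractible, so $\varepsilon$ is a quasi-isomorphism. As $K_{m+1}=0$, we have $c=\varepsilon(\hat c)$ for a cycle $\hat c=\sum\tau\otimes c_\tau$.

For $x$ in the relative interior of $\tau$, the complex $K(x)$ is spanned by the $\sigma$ with $\tau\subset O_\sigma$. Let $j$ be the largest dimension of a simplex occurring in $\hat c$. For $\dim\tau=j$, the chain $c_\tau$ is an $(m-j)$-cycle of this $K(x)$. If these cycles are all boundaries, we can subtract a boundary in $M$ and lower $j$, without changing $\varepsilon(\hat c)$.

In case (a) we reach $j=0$, which is the assertion.

In case (b) we reach $\hat c=\sum x\otimes c_x+\sum[x,x']\otimes c_{xx'}$. Here the $c_{xx'}$ are cycles, $c=\sum c_x$, and
$$\sum x\otimes\partial c_x+\sum(x'\otimes c_{xx'}-x\otimes c_{xx'})=0.$$
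Apply $\psi_x$ to the coefficient of each vertex $x$ and add. This gives
$$\varphi(c)+\sum\big(\psi_{x'}(c_{xx'})-\psi_x(c_{xx'})\big)=0.$$
The function $y\mapsto\psi_y(c_{xx'})$ is locally constant on the segment $[x,x']$, so each difference vanishes. ∎

Suppose that all labels have height at most $s$, and that $\operatorname{ht}z\ge s$. Then the polytope $O=\{x\le z:\operatorname{ht}x=s\}$ satisfies $K(O)=K(z)$, since it meets the segment from any label $z_\sigma\le z$ to $z$. If moreover $H_i(K(x))=0$ for $i<m$ and $\operatorname{ht}x=s$, then Lemma 5(a) gives
$$T(z)=\sum_{x\le z,\ \operatorname{ht}x=s}T(x).\tag{2}$$

## 4. Koszulness: proof of Theorem 1(a)

Take $\ell=2d$. Let $D^n$ be the augmented chain complex of the order complex of
$$\{\gamma\in C\cap\Gamma:1\le\deg\gamma\le n\}.$$
A chain with $i$ elements is placed in degree $i$ and labelled by its largest element. The empty chain has label $0$. Thus $D^n$ is a labelled complex of length $n$. We prove
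$$H_i(D^n(z))=0\quad\text{for $i<n$ and all real $z$ with }\operatorname{ht}z\ge n\ell+d.\tag{3}$$

This implies the theorem. Indeed, for $z\in C\cap\Gamma$ of degree $n+1$, the normalized bar complex gives $\operatorname{Tor}^R_i(\Bbbk,\Bbbk)_z=H_{i-1}(D^n(z))$, as in [LS]. By (3), this vanishes unless $i=n+1$.

Statement (3) is trivial for $n=0$. Assume it for $n$, write $T(x)=H_n(D^n(x))$, and let $\operatorname{ht}z\ge(n+1)\ell+d$. There is an exact sequence
$$0\to D^n(z)\to D^{n+1}(z)\to\bigoplus_gD^n(g)[1]\to0.$$
Here $g$ runs over the points of $C\cap\Gamma$ of degree $n+1$ with $g\le z$, and $[1]$ raises homological degree by one. The connecting maps are induced, up to sign, by inclusions. By the induction hypothesis, it remains to prove that $T(z)$ equals
$$U:=\sum_gT(g).$$
By (2), we may assume that $\operatorname{ht}z=(n+1)\ell+d$.

Suppose $T(z)\ne U$. Let
$$O=\{x\le z:\operatorname{ht}x=n\ell+d\}=z-2dA,\qquad Y=\{x\in O:T(x)\not\subset U\}.$$
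The set $Y$ is nonempty by (2) and closed by (1). Let $r$ be the function of Section 2 for the pair $(A,A)$. Choose $x\in Y$ maximizing $r(z-x)$. Then
$$O'=\{x'\in O:r(z-x')>r(z-x)\}$$
is convex and disjoint from $Y$.

*Claim: there is a label $\gamma\le x$ of $D^n$ such that no point of $O'$ is $\ge\gamma$.*

Otherwise, choose a point of $O'$ above each label $\gamma\le x$, and let $O''\subset O'$ be the convex hull of these points. Then $D^n(x)\subset D^n(O'')$. Lemma 5(a) gives $T(x)\subset\sum_{x'\in O''}T(x')\subset U$, contrary to $x\in Y$. This proves the claim.

Put $s=\operatorname{ht}(x-\gamma)\ge d$. By the claim, $x$ maximizes $r(z-\cdot)$ on the polytope $\gamma+sA$. The optimality condition for polyhedral functions (linear programming duality) gives a supergradient $w$ of $r$ at $z-x$ such that $x$ minimizes $w$ on $\gamma+sA$. Thus $x=\gamma+sf$, where $f$ lies in the face $F$ of $A$ on which $w$ is minimal.

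Let $v$ be a vertex of $F$. Since $s+d$ is a multiple of $\ell$, the point $g_0=\gamma+(s+d)v$ lies in $\Gamma$. Moreover,
$$q_0:=g_0-x=dv+s(v-f)\in\operatorname{aff}(dF).$$
Proposition 4 gives $q\in dA$ with $g:=x+q\in\Gamma$ and $z-g\in dA$. Hence $0\le x\le g\le z$ and $\deg g=n+1$. So $T(x)\subset T(g)\subset U$, a contradiction. ∎

## 5. A connected form of convex-normality

This section is needed only for the bound $p+2d^2-d$. Put
$$h=2d^2+d+1.$$
Call $g,g'\in G$ *$y$-adjacent* if there is a real point $\zeta$ of height $\ell+1$ with $g,g'\le\zeta\le y$.

**Lemma 6.** *Let $\ell\ge2d$ and $s>\ell+h$. To each $y$ in the relative interior of $sA$ one can assign a nonempty set $X(y)\subset\{g\in G:g\le y\}$ such that:*

*(i) any two points of $X(y)$ are joined by a sequence of $y$-adjacencies in $G$;*

*(ii) $X(y')\subset X(y)$ for all $y'$ sufficiently near $y$.*

*Proof.* **Step 1: choosing a face.** We use exponential measures on $A$, as in the entropic barrier of [BE]. Let $\kappa=(2d+1)(d+1)$, so that $s-\kappa>\ell-2d\ge0$. For linear forms $w$ in the first $d$ coordinates, consider
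$$\kappa\log\int_Ae^{w(x)}dx+(s-\kappa)\max_Aw-w(y).$$
This function of $w$ is strictly convex. It tends to infinity, locally uniformly in $y$, because $y$ is interior to $sA$. So it has a unique minimizer $w=w(y)$, which is continuous in $y$.

Let $F=F(y)$ be the face of $A$ on which $w$ is maximal. Let $\beta$ be the barycentre of the measure $e^wdx$ on $A$. The optimality condition says that
$$y=\kappa\beta+(s-\kappa)f\quad\text{for some }f\in F.$$
This equation shows that $f=f(y)$ is continuous too.

We claim that $a\le(d+1)\beta$ for every $a\in F$. Let $\eta$ be a linear form that is nonnegative on $C$. The integral of $\eta e^w$ over $a+\tau(A-a)$ is nondecreasing for $\tau\in[0,1]$. Change variables to $A$ and differentiate at $\tau=1$. This gives
$$\int_A\big((d+1)\eta(x)-\eta(a)+\eta(x)\,w(x-a)\big)e^{w(x)}dx\ge0.$$
Since $w(x-a)\le0$, we obtain $(d+1)\eta(\beta)\ge\eta(a)$, which proves the claim.

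Put $o=(\ell-2d)f$ and $\Xi=o+2dF\subset\ell F$. By the claim,
$$g+a\le y\qquad\text{for all }g\in\Xi,\ a\in F.\tag{4}$$

**Step 2: the set $X(y)$.** Let $\Lambda_F$ be the group generated by the primitive edge vectors of $F$. Put $L_F=\ell v+\Lambda_F\subset\Gamma$, where $v$ is a vertex of $F$. This coset does not depend on $v$, because $\ell F$ has integer edge lengths and a connected graph. Define
$$X(y)=L_F\cap\bigcup_{v\text{ vertex of }F}(o+dv+dF).$$
By (4), this is a set of points $g\in G$ with $g\le y$.

If (ii) failed, there would be a sequence $y_j\to y$ and a fixed point $g\in X(y_j)\setminus X(y)$. Pass to a subsequence on which the face $F(y_j)=F'$ and the vertex $v$ witnessing $g\in X(y_j)$ are constant. Continuity of $w$ gives $F'\subset F$, so $L_{F'}\subset L_F$. Continuity of $f$ gives $g\in o+dv+dF'$. Thus $g\in X(y)$, a contradiction.

**Step 3: connectivity.** A *step* joins two points $g,g+u$ of $L_F\cap\Xi$, where $u$ is a primitive edge vector of $F$. Such points are $y$-adjacent: choose $a$ with $a,a+u\in F$, put $\zeta=g+u+a$, and use (4).

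Choose a vertex $v$ of $F$ and linearly independent primitive edge vectors $u_1,\dots,u_k$ of $F$ at $v$, where $k=\dim F$. Put
$$\Pi=dv+\sum_i[0,u_i]\subset dF,\qquad X_\Pi=L_F\cap(o+\Pi+dF)\subset\Xi.$$
We show that $X_\Pi$ is connected by steps.

Fix a coset of $\bigoplus\mathbb Zu_i$ in $L_F$. For $q\in dF$, the points of this coset in $o+\Pi+q$ form a nonempty set, connected by the steps $\pm u_i$. The corresponding set for any sufficiently near $q'$ is contained in this one. Since $dF$ is connected, all points of the coset in $X_\Pi$ lie in one component. Taking $q=dv$ also shows that $X(y)\ne\emptyset$.

Now let $u$ be any primitive edge vector of $F$, with $a,a+u\in F$. Our coset has a point $g$ in $o+\Pi+(d-1)v+a$, and then $g+u\in X_\Pi$. So cosets that differ by $u$ lie in the same component. The vectors $u$ generate $\Lambda_F$, so $X_\Pi$ is connected.

If $\Pi'$ is another such parallelepiped, based at $dv'$, then the nonempty set $L_F\cap(o+\Pi+dv')$ lies in both $X_\Pi$ and $X_{\Pi'}$. Thus the union of all the $X_\Pi$ is connected. It contains $X(y)$, which proves (i). ∎

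## 6. Syzygies: proof of Theorem 1(b)

Define
$$b_m=\begin{cases}md,&0\le m\le2d+1,\\ b_{m-1}+1,&m\ge2d+2.\end{cases}$$
Then $b_{2d+2}=h$ and $b_{p+1}=\min\{(p+1)d,\ p+2d^2-d\}$. Take $\ell=b_{p+1}$.

Let $E$ be the labelled complex $\Bbbk^G\to\Bbbk$ in degrees $1$ and $0$. The basis element $g$ has label $g$ and maps to $1$, which has label $0$. Let $E^m=E^{\otimes m}$, where labels add, and put $T^m(x)=H_m(E^m(x))$. These complexes are a real-graded version of the tensor powers of the kernel bundle, as used in [EL].

Splitting off the last factor gives the exact sequence
$$0\to E^m(z)\to E^{m+1}(z)\to\bigoplus_{g\in G}E^m(z-g)[1]\to0.\tag{5}$$
Its connecting maps are induced, up to sign, by inclusions.

**Proposition 7.** *The following hold for $0\le m\le p$ and all real $z$.*

- $(A_m)$: $H_i(E^m(z))=0$ *if $i<m$ and* $\operatorname{ht}z\ge m\ell+b_m$.
- $(B_m)$: $H_i(E^m(z))=0$ *if $i<m-1$ and* $\operatorname{ht}z\ge m\ell$.
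- $(C_m)$: $T^m(z)=\sum_{g\in G}T^m(z-g)$ *if* $\operatorname{ht}z\ge(m+1)\ell+b_{m+1}$.

*Proof.* Statements $(A_0)$ and $(B_0)$ are trivial. By (5), $(A_m)$ and $(C_m)$ imply $(A_{m+1})$. Since $\ell\ge b_m$, the same sequence shows that $(A_m)$ and $(B_m)$ imply $(B_{m+1})$.

It remains to deduce $(C_m)$ from $(A_m)$ and $(B_m)$. Write $K=E^m$, $T=T^m$ and $U=\sum_gT(z-g)$.

*Case $m\le2d$.* Here $b_{m+1}=b_m+d$. By $(A_m)$ and (2), the space $T(z)$ is spanned by the $T(x)$ with $z-x\in(\ell+d)A$. Theorem 2 gives $(\ell+d)A=G+dA$. So each such $x$ satisfies $x\le z-g$ for some $g\in G$, and $T(x)\subset U$.

*Case $m\ge2d+1$.* Here $\ell\ge b_{m+1}=b_m+1\ge h$. Let $\varphi:K_m\to K_m/U$ be the quotient map.

By $(A_m)$, each $(m-1)$-cycle $a$ of $K(z-g)$ has the form $\partial c$ with $c\in K(z-g)_m$. Put $\psi^g(a)=\varphi(c)$. This is well defined, because $T(z-g)\subset U$.

Let $O=z-(\ell+h)A$. Its points have height at least $m\ell$. So $K(O)=K(z)$, and $(B_m)$ applies on $O$.

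By (1), we can choose $\delta\in\operatorname{int}C$ so small that $K(z+\delta-g)=K(z-g)$ for all $g\in G$. For $x\in O$ put $y=z+\delta-x$. This point lies in the relative interior of $sA$, where $s=\ell+h+\operatorname{ht}\delta$. Thus Lemma 6 applies to it. For every $g\in G$ with $g\le y$ we have $K(x)\subset K(z-g)$.

Suppose that $g$ and $g'$ are $y$-adjacent through $\zeta$. Then
$$K(x)\subset K(z+\delta-\zeta)\subset K(z-g)\cap K(z-g'),\qquad\operatorname{ht}(z+\delta-\zeta)\ge m\ell+b_m.$$
By $(A_m)$, every $(m-1)$-cycle of $K(x)$ bounds in the middle complex. So $\psi^g$ and $\psi^{g'}$ agree on the $(m-1)$-cycles of $K(x)$.

By Lemma 6(i), all the maps $\psi^g$ with $g\in X(y)$ therefore have the same restriction $\psi_x$ to these cycles. By construction and Lemma 6(ii), the maps $\psi_x$ satisfy the hypotheses of Lemma 5(b). Hence $\varphi$ vanishes on $T(z)$, that is, $T(z)=U$. ∎

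We finish with a reduction that goes back to Kempf and works in every characteristic (compare [C]). Put
$$N^m=\bigoplus_{z\in\Gamma,\ \deg z\ge m+1}T^m(z).$$
This is a graded $S$-module, on which $g\in G$ acts by the inclusions $T^m(z)\subset T^m(z+g)$. We have $N^0=R_{\ge1}$. For $m\le p$, sequence (5) and statement $(C_m)$ give an exact sequence
$$0\to N^{m+1}\to R_1\otimes_\Bbbk N^m\to N^m_{\ge m+2}\to0,\tag{6}$$
because $\ell\ge b_{m+1}$.

Abbreviate $\operatorname{Tor}^S_i(-,\Bbbk)$ to $\operatorname{Tor}_i(-)$, and let $j\ge i+m+2$. The module $N^m/N^m_{\ge m+2}$ is concentrated in degree $m+1$, so its $\operatorname{Tor}_i$ is concentrated in degree $i+m+1$. Hence the second map in
$$\operatorname{Tor}_i(R_1\otimes N^m)_j\to\operatorname{Tor}_i(N^m_{\ge m+2})_j\to\operatorname{Tor}_i(N^m)_j$$
is surjective. The composite is zero, since the variables of $S$ annihilate Tor. By (6), it follows that $\operatorname{Tor}_i(N^m)_j$ is a subquotient of $\operatorname{Tor}_{i-1}(N^{m+1})_j$.

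Now let $i\le p$ and $j\ge i+2$. Iterating from $m=0$ shows that $\operatorname{Tor}_i(R_{\ge1})_j$ is a subquotient of $\operatorname{Tor}_{-1}(N^{i+1})_j=0$. Also $\operatorname{Tor}_i(R/R_{\ge1})_j=0$, because $j\ne i$. Therefore $\operatorname{Tor}_i(R)_j=0$, which is property $N_p$. ∎
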